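\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{{\rm i}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\En}{\mathcal E}
\newcommand{\XX}{\mathcal X}
\newcommand{\tA}{\widetilde A}
\newcommand{\tE}{\widetilde E}
\newcommand{\ball}{\mathbb B}
\newcommand{\loc}{{\rm loc}}
\newcommand{\bZ}{\mathbf Z}
\numberwithin{equation}{section}

\begin{document}

\title{On global attraction and Bohr transitions in the
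Maxwell--Schr\"odinger system with a trapping potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Maxwell--Schr\"odinger system in $\R^3$ with a generic short range
potential having any number of eigenvalues. We show that every finite energy
solution of small charge, however large its energy, converges locally to a single
stationary orbit, and that every small excited state is joined by an exact
solution to a state of lower level. For weak coupling and short range potentials
this proves the global attraction conjectured by Komech as the dynamical form of
Bohr's postulate on quantum transitions.
\end{abstract}

\noindent{\bf Keywords:} Maxwell--Schr\"odinger system, standing waves, Fermi
Golden Rule.

\section{Introduction}\label{sec:intro}

We consider the Maxwell--Schr\"odinger system (MS) in the Coulomb gauge,
\begin{equation}\label{eq:MS}
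\left\{\begin{aligned}
&\im\partial_t\psi=-D\cdot D\psi+(V+A_0)\psi,\qquad A_0=(-\Delta)^{-1}\rho,\\
&\partial_t^2A-\Delta A=\mathcal PJ,\qquad \dv A=0,\qquad (t,x)\in\R\times\R^3,
\end{aligned}\right.
\end{equation}
where $\psi$ is $\C$-valued, $A$ is $\R^3$-valued, $\mathcal P$ is the projection
onto divergence free fields, and
\[
D=\nabla-\im A,\qquad \rho=|\psi|^2,\qquad J=2\Im(\overline\psi D\psi).
\]
The electric and magnetic fields are $E=-\partial_tA-\nabla A_0$ and $B=\curl A$.

We write $\jx=\sqrt{1+|x|^2}$, $\ball_r=\{|x|<r\}$, $(f,f')=\int\overline ff'dx$
and $\widehat f(\xi)=\int e^{-\im\xi\cdot x}f\,dx$. The norm of $L^p(\R^3)$ is
$\|\cdot\|_p$. We use the spaces $\Sigma=\{f:\jx^{20}f\in H^{20}\}$,
$\dot H^1=\{f\in L^6:\nabla f\in L^2\}$ and
\[
\XX=\{(\psi,A,\dot A)\in H^1\times\dot H^1\times L^2:\ \dv A=\dv\dot A=0\}.
\]
The charge is $\|\psi\|_2^2$, and the energy is the functional on $\XX$
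\[
\En=\int_{\R^3}\Big(|D\psi|^2+V|\psi|^2+\tfrac12|E|^2+\tfrac12|B|^2\Big)dx .
\]
Set $H=-\Delta+V$. Our hypotheses concern $V$ only.
\begin{itemize}
\item[(H1)] $V$ belongs to the Schwartz space $\mathcal S(\R^3,\R)$.
\item[(H2)] The eigenvalues $e_1<\dots<e_n<0$ of $H$ are simple, and $Hf=0$ has
no nonzero solution with $|f|\le C\jx^{-1}$. We fix real normalized
eigenfunctions $\phi_1,\dots,\phi_n$.
\item[(H3)] The Bohr frequencies $\omega_{jk}=e_k-e_j$, $j<k$, are pairwise
distinct.
\item[(H4)] For $j<k$, the Fourier transform of $\nabla\phi_j\times\nabla\phi_k$
does not vanish identically on the sphere $|\xi|=\omega_{jk}$.
\end{itemize}
Hypothesis (H4) is the Fermi Golden Rule (FGR) of this problem. The case $n=0$ is
allowed, and then the bound states below are to be read as $0$. The following is
proved in Appendix \ref{app:gen}.

\begin{proposition}[Genericity]\label{prop:gen}
The potentials satisfying {\rm(H2)--(H4)} form an open dense subset of
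$\mathcal S(\R^3,\R)$.
\end{proposition}

Each eigenvalue gives rise to a family of stationary orbits.

\begin{proposition}[Bound states]\label{prop:bs}
There are $s_0>0$ and smooth maps
$[0,s_0]\ni s\mapsto(e_j(s),\phi_j(s))\in\R\times\Sigma$, equal to $(e_j,\phi_j)$
at $s=0$, such that $\phi_j(s)$ is real, $\|\phi_j(s)\|_2=1$,
$e_1(s)<\dots<e_n(s)<0$ and
\[
\big(H+s(-\Delta)^{-1}(\phi_j(s)^2)\big)\phi_j(s)=e_j(s)\phi_j(s).
\]
If $Q_j(\zeta):=\zeta\phi_j(|\zeta|^2)$ and $s=|\zeta|^2$, then
$(\psi,A)=(e^{-\im e_j(s)t}Q_j(\zeta),0)$ solves \eqref{eq:MS}. It has charge $s$
and energy $\En_j(s)=\int_0^se_j(s')ds'$.
\end{proposition}

This is the usual bifurcation from a simple eigenvalue. It follows from the
implicit function theorem, since $H-e_j$ is Fredholm of index $0$ from $\Sigma$
to $\jx^{-20}H^{18}$.

\begin{definition}\label{def:sol}
A \emph{finite energy solution} on an interval $I$ is a distributional solution
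of \eqref{eq:MS} with $(\psi,A,\partial_tA)\in L^\infty(I,\XX)$.
\end{definition}

Every datum in $\XX$ has a finite energy solution on $\R$, see Lemma
\ref{lem:exist}. We do not need uniqueness, because our main result applies to
all of them.

\begin{theorem}\label{thm:main}
Assume {\rm(H1)--(H4)}. There is $\epsilon_0>0$, depending only on $V$, with the
following property. For every finite energy solution on $[0,\infty)$ with
$\epsilon:=\|\psi(0)\|_2\le\epsilon_0$ there are an index $j_0$, a number
$s_+\in[0,\epsilon^2]$ and a continuous real function $\vartheta$ such that, for
$Q_+=Q_{j_0}(\sqrt{s_+})$ and as $t\to+\infty$,
\begin{equation}\label{eq:as1}
\big(e^{\im\vartheta(t)}\psi(t),A(t),\partial_tA(t)\big)\rightharpoonup(Q_+,0,0)
\quad\text{weakly in }\XX .
\end{equation}
Furthermore $\vartheta(t+\tau)-\vartheta(t)\to e_{j_0}(s_+)\tau$ for every
$\tau$, and for every $r>0$
\begin{equation}\label{eq:as2}
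\int_t^{t+1}\Big(\|e^{\im\vartheta}\psi-Q_+\|^2_{H^1(\ball_r)}
+\|A\|^2_{H^1(\ball_r)}+\|\partial_tA\|^2_{L^2(\ball_r)}\Big)dt'\to0 .
\end{equation}
\end{theorem}

The same holds as $t\to-\infty$, by the symmetry
$(\psi,A)(t)\mapsto(\overline\psi,-A)(-t)$. Our second theorem shows that the two
limits can belong to different levels.

\begin{theorem}\label{thm:trans}
Assume {\rm(H1)--(H4)}, and let $2\le j\le n$ and $0<\epsilon\le\epsilon_0$, with
$\epsilon_0=\epsilon_0(V)$ small enough.
\begin{itemize}
\item[(1)] If the solution in Theorem \ref{thm:main} has
$\sup_t\En(t)<\En_j(\epsilon^2)$, then $j_0<j$ and $s_+>0$. There are such
solutions with data arbitrarily close to $(Q_j(\epsilon),0,0)$ in $\XX$.
\item[(2)] There is a finite energy solution on $\R$ which, as $t\to-\infty$,
converges to $(Q_j(\epsilon),0,0)$ strongly in $\XX$ up to a phase, and which, as
$t\to+\infty$, satisfies \eqref{eq:as1}--\eqref{eq:as2} with $j_0<j$ and $s_+>0$.
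\end{itemize}
\end{theorem}

\begin{remark}\label{rem:coupling}
Nothing is assumed on the size of $\nabla\psi(0)$, $E(0)$, $B(0)$, and there are
no weights or symmetries. Small charge is the same as weak coupling. Indeed, if
$(\psi,A)$ solves MS with coupling constant $\kappa$ and $\|\psi\|_2=1$, then
$(\kappa\psi,\kappa A)$ solves \eqref{eq:MS}. So for $0<|\kappa|\le\epsilon_0$
Theorem \ref{thm:main} describes \emph{all} normalized finite energy solutions.
The solution in claim (2) of Theorem \ref{thm:trans} has no incoming radiation,
so it represents spontaneous emission.
\end{remark}

\begin{remark}\label{rem:limits}
We do not treat large charges, Coulomb potentials or external magnetic fields. By
\eqref{eq:as1}, $(e^{\im\vartheta}\psi,A)$ converges strongly in
$H^\sigma(\ball_r)$ for all $\sigma<1$. For $\sigma=1$ we prove convergence only
in the mean, as in \eqref{eq:as2}.
\end{remark}

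Bohr postulated that an atom stays in a stationary state, apart from transitions
to other stationary states which are accompanied by radiation. The linear
Schr\"odinger equation cannot account for this, since superpositions of
eigenstates persist. That the self-generated Maxwell field should destroy them is
an old idea, see the formal theory of Crisp and Jaynes \cite{CJ}. Komech has
turned it into a conjecture: for MS with static external potentials, every finite
energy solution converges locally to stationary orbits as $t\to\pm\infty$. It is
stated as an open problem in \cite[Sect.~2]{Ko}, and it is the motivation of the
theory surveyed in \cite{KK}. That theory has produced global attraction for
model equations, for example for a Klein--Gordon field coupled to a nonlinear
oscillator \cite{KoKo} and for a classical extended charge in the Maxwell field
\cite{KS}.

For MS itself, with $V=0$, global weak solutions are constructed in \cite{GNS},
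global well posedness is proved in \cite{NW,BT}, and modified wave operators are
constructed in \cite{Ts,GV}. Stationary orbits in a Coulomb potential are found
in \cite{CG}. Recently Chen and Mezher \cite{ChM} have studied resonance cascades
in a different mean field model of bosons and photons, where the particle
spectrum is purely discrete. We know of no earlier proof of attraction to nonzero
stationary orbits of MS, even for data close to the ground state. Theorem
\ref{thm:main} and Proposition \ref{prop:gen} prove the conjecture for weak
coupling and generic Schwartz potentials, in the topologies of Remark
\ref{rem:limits}.

The mechanism we use is that of Cuccagna and Tarulli \cite{CT} for the nonlinear
Dirac equation, and of Cuccagna and Maeda \cite{CM1} for the nonlinear
Schr\"odinger equation, which in turn build on \cite{Si,BP,SW1,TY,SW2}. One writes
the solution as $\sum_jQ_j(z_j)+\eta$, with all the nonlinear bound states present
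at once. The coupling to the continuum produces a sum of squares, which makes
certain mixed monomials in $z$ square integrable in time. Hence at most one $z_j$
survives. For MS the relevant continuum is that of the Maxwell field. To leading
order the current is
\begin{equation}\label{eq:Jjk}
\sum_{j<k}2\Im(Z_{jk})J_{jk},\qquad Z_{jk}:=\overline z_jz_k,\qquad
J_{jk}:=\phi_j\nabla\phi_k-\phi_k\nabla\phi_j ,
\end{equation}
and $Z_{jk}$ oscillates with frequency $\omega_{jk}$. Heuristically, the radiated
power is a multiple of $\sum_{j<k}\omega_{jk}^2\Gamma_{jk}|Z_{jk}|^2$, where
\begin{equation}\label{eq:Gamma}
\Gamma_{jk}:=\int_{S^2}|\sigma\times\widehat J_{jk}(\omega_{jk}\sigma)|^2d\sigma .
\end{equation}
Since $\curl J_{jk}=2\nabla\phi_j\times\nabla\phi_k$, hypothesis (H4) says that
$\Gamma_{jk}>0$.

In \cite{CT,CM1} the solutions are small, the nonlinearity is short range, and the
argument is closed by Strichartz estimates. Here the interaction is long range and
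contains a derivative, and the fields are large. So we never treat the interaction
far from the origin as a perturbation. We use instead the balance law of the
\emph{total} momentum, from which the Lorentz force drops out. In Sect.
\ref{sec:virial} we remove from this law the contribution of the bound states and
of their Coulomb field. The result bounds the remainder on a large ball
$\ball_R$, whose size we call $g$, by a quantity $Y$ which measures the $Z_{jk}$
and the size of $\eta$ near the origin. The constant does not depend on $R$. In
Sect. \ref{sec:disp} local decay and the FGR bound $Y$ by a small multiple of $g$.
All terms of higher order in the fields are handled by saturation, which is why
$\epsilon_0$ does not depend on the energy.

Virial identities of this kind go back to Morawetz \cite{Mo} and Lin and Strauss
\cite{LS}. Their combination with the FGR is due to Kowalczyk, Martel and Mu\~noz
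\cite{KMM}. We take from Kowalczyk and Martel \cite{KM} the idea of testing
against a truncated generalized eigenfunction, and from \cite{CM2} that of using
virial estimates for the selection of standing waves. These three papers concern
small perturbations in dimension one.

\section{Notation and coordinates}\label{sec:coord}

\subsection{Notation}

We fix a parameter $R\ge1$, to be chosen in Sect. \ref{sec:disp}, and set
$w=\langle x/R\rangle^{-1}\ge\jx^{-1}$. The constants in $\lesssim$ and $O(\cdot)$
depend only on $V$ and on fixed test functions. The constants $C_R$ may depend
also on $R$. Outside the appendices, \emph{no constant depends on the solution}.
Identities involving time derivatives hold for a.e.\ $t$.

For a finite energy solution we have $D\psi\in L^\infty L^2$,
$J\in L^\infty(L^1\cap L^{3/2})$ and
$\partial_t\psi,\partial_t^2A\in L^\infty H^{-1}$. So the solution is weakly
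continuous in $\XX$. The first equation in \eqref{eq:MS} can be paired with
$H^1$ functions, and this gives $\|\psi(t)\|_2=\epsilon$ for all $t$ and
$\partial_t\rho+\dv J=0$. It follows that
\begin{equation}\label{eq:Maxwell}
\partial_tE=\curl B-J,\qquad\partial_tB=-\curl E,\qquad\dv E=\rho,\qquad\dv B=0 .
\end{equation}

\subsection{Coordinates}

For small $z\in\C^n$ let $\Phi(z)=\sum_jQ_j(z_j)$ and $s_j=|z_j|^2$.

\begin{lemma}\label{lem:dec}
Every $u$ with $\|u\|_2=\epsilon$ small can be written as $u=\Phi(z)+\eta$, with
$(\phi_k,\eta)=0$ for all $k$ and $|z|+\|\eta\|_2\lesssim\epsilon$. Here $z$ is a
smooth function of the numbers $(\phi_k,u)$, and
$z(e^{\im\alpha}u)=e^{\im\alpha}z(u)$.
\end{lemma}
\begin{proof}
The map $z\mapsto((\phi_k,\Phi(z)))_k=z+O(|z|^3)$ is a local diffeomorphism which
commutes with phase rotations.
\end{proof}

The values of $A$ and $A_0$ near the origin are not controlled by local norms of
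the fields. We therefore pass to a variant of the dipole gauge of atomic physics.
Fix a real $\theta\in C_c^\infty(\ball_1)$ with $\int\theta=1$ and set
\[
a(t)=\int\theta A(t)\,dx,\qquad\tA=A-a,\qquad
u=e^{-\im(a(t)\cdot x+b(t))}\psi=\Phi(z)+\eta .
\]
By Lemma \ref{lem:dec} the $s_j$ do not depend on the real function $b$. So we can
define
\[
\rho_0=\sum_j|Q_j(z_j)|^2,\qquad U=(-\Delta)^{-1}\rho_0,\qquad E_0=-\nabla U,
\]
and then fix $b$ by $b(0)=0$ and $\dot b=-\int\theta(A_0-U)dx$. The functions
$a,b,z$ are Lipschitz. With $W=A_0-U+\dot b+\dot a\cdot x$ we have
\begin{equation}\label{eq:u}
\im\partial_tu=(H+U)u+F(u),\qquad F(v):=2\im\dv(\tA v)+|\tA|^2v+Wv .
\end{equation}
The deviations of the covariant gradient and of the electric field are
\begin{equation}\label{eq:dev}
\begin{aligned}
\Pi&:=(\nabla-\im\tA)u-\nabla\Phi=\nabla\eta-\im\tA u,\\
\tE&:=E-E_0=-\partial_tA-\nabla(A_0-U)=-\partial_t\tA-\nabla W .
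\end{aligned}
\end{equation}
We set $\|v\|_\loc=\|\jx^{-4}v\|_2$, $\|v\|_*=\|\jx^{-8}v\|_{H^{-2}}$,
$|\bZ|=\sum_{j<k}|Z_{jk}|$, and define three nonnegative functions of $t$ by
\begin{equation}\label{eq:gY}
\begin{gathered}
g^2=\int\Big(w^2\big(|\Pi|^2+|\tE|^2+|B|^2\big)+R^{-2}w^4|\eta|^2\Big)dx,\\
Y=|\bZ|+\|\eta\|_\loc,\qquad h=Y+g+g^2 .
\end{gathered}
\end{equation}
We always have $Y\lesssim\epsilon$. The function $g$ is bounded, but it need not
be small.

\begin{lemma}\label{lem:pot}
We have
\[
\|\jx^{-1}(\nabla A,\partial_tA)\|_2+\|\jx^{-2}\tA\|_{H^1}
+\|\jx^{-2}\partial_t\tA\|_2+\|\jx^{-3}W\|_{H^1}\lesssim g .
\]
\end{lemma}
\begin{proof}
The weight $\jx^{-2}$ is in the Muckenhoupt class $A_2(\R^3)$, so the Riesz
transforms are bounded on $L^2(\jx^{-2}dx)$, see \cite[Ch.~V]{St}. Since
\[
\nabla A=\nabla\curl(-\Delta)^{-1}B,\qquad\partial_tA=-\mathcal P\tE,\qquad
\nabla(A_0-U)=-(1-\mathcal P)\tE,
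\]
these three functions have norm $O(g)$ in that space. In particular
$|\dot a|\lesssim g$. Next, for real $f\in\dot H^1+\R$, integration by parts gives
\[
\int\jx^{-4}f^2=4\int\jx^{-6}f^2+2\int\jx^{-4}f\,x\cdot\nabla f .
\]
Hence $\|\jx^{-2}f\|_2\lesssim\|f\|_{L^2(\ball_3)}+\|\jx^{-1}\nabla f\|_2$. If
$\int\theta f=0$, the Poincar\'e inequality on $\ball_3$ then yields
$\|\jx^{-2}f\|_{H^1}\lesssim\|\jx^{-1}\nabla f\|_2$. We apply this to the
components of $\tA$ and to $A_0-U+\dot b$.
\end{proof}

\begin{lemma}\label{lem:mod}
Set $\mu_j=\dot z_j+\im e_j(s_j)z_j$ and
$\mathcal R=(H+U)\Phi-\im\partial_t\Phi$. Then
\begin{gather}
\im\partial_t\eta=(H+U)\eta+F(u)+\mathcal R,\label{eq:eta}\\
\|F(v)\|_*\lesssim(g+g^2)\|v\|_\loc,\label{eq:F}\\
|\mu|+\|\mathcal R\|_\Sigma+\|U\eta+F(u)\|_*\lesssim\epsilon h,\label{eq:mod}\\
|\dot s_j|+|\dot Z_{jk}+\im\omega_{jk}Z_{jk}|\lesssim\epsilon^2h .\label{eq:Z}
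\end{gather}
\end{lemma}
\begin{proof}
Equation \eqref{eq:eta} follows from \eqref{eq:u}. By Lemma \ref{lem:pot} and
$H^1\subset L^6$,
\[
\|\jx^{-6}\tA v\|_{3/2}+\|\jx^{-7}Wv\|_{3/2}\lesssim g\|v\|_\loc,\qquad
\|\jx^{-8}|\tA|^2v\|_{6/5}\lesssim g^2\|v\|_\loc .
\]
Since $L^{3/2}$ and $L^{6/5}$ embed in $H^{-1}$, we get \eqref{eq:F}. Together with
$\|U\|_\infty\lesssim\epsilon^2$ this bounds the last term in \eqref{eq:mod}. By
Proposition \ref{prop:bs},
\[
\mathcal R=\sum_{j\ne k}\big((-\Delta)^{-1}|Q_k(z_k)|^2\big)Q_j(z_j)
-\im\,d\Phi(z)\mu ,
\]
where $d\Phi$ is the real differential. The sum is $O(\epsilon|\bZ|)$ in $\Sigma$,
and $(\phi_k,d\Phi(z)\mu)=\mu_k+O(\epsilon^2|\mu|)$. Pairing \eqref{eq:eta} with
$\phi_k$ gives $(\phi_k,U\eta+F(u)+\mathcal R)=0$. So $|\mu|\lesssim\epsilon h$,
and \eqref{eq:mod} follows. Finally \eqref{eq:Z} follows from \eqref{eq:mod} and
$e_j(s_j)-e_j=O(\epsilon^2)$.
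\end{proof}

\section{Invariants and the momentum law}\label{sec:inv}

The next lemma is standard. For $V=0$ existence was first proved in \cite{GNS}.

\begin{lemma}\label{lem:exist}
The following facts hold.
\begin{itemize}
\item[(1)] $\En$ is sequentially weakly lower semicontinuous on $\XX$.
\item[(2)] A sequence of solutions which is bounded in $L^\infty(\R,\XX)$ has a
subsequence converging weakly in $\XX$, locally uniformly in $t$, to a finite
energy solution.
\item[(3)] Every datum in $\XX$ has a finite energy solution on $\R$ with
$\En(t)\le\En(0)$ for all $t$.
\end{itemize}
\end{lemma}
\begin{proof}
Along a weakly convergent sequence in $\XX$, $\psi$ and $A$ converge in
$L^p(\ball_r)$ for all $p<6$ and $r>0$. So $\int V|\psi|^2$ converges, $D\psi$, $E$
and $B$ converge weakly in $L^2$, and the right hand sides of the two evolution
equations converge weakly in $H^{-1}$. This gives (1) and, by the Arzel\`a--Ascoli
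theorem, (2).

For (3), apply the Fourier projection onto $\{N^{-1}\le|\xi|\le N\}$ to the datum
and to these right hand sides. The result is a Hamiltonian ordinary differential
equation in a closed subspace of $\XX$, which conserves charge and energy. These
two quantities bound the norm of $\XX$, because
$\|\psi\|_6\lesssim\|\nabla|\psi|\|_2\le\|D\psi\|_2$ and
$\|\nabla\psi\|_2\le\|D\psi\|_2+\|A\|_6\|\psi\|_3$. So the approximate solutions
are global and uniformly bounded. We let $N\to\infty$ as in (2) and use (1).
\end{proof}

We introduce the smooth curl free vector field
\[
X(x)=R\arctan(|x|/R)\,\frac x{|x|}.
\]
We have $|X|\le\min(|x|,2R)$, and $|\partial^\alpha X|\le C_\alpha$ for
$|\alpha|\ge1$ uniformly in $R$. The symmetric matrix $\nabla X$ has the simple
eigenvalue $w^2$ and the double eigenvalue $|X|/|x|\ge w^2$. Moreover
$-\Delta\dv X=2R^{-2}(5+|x/R|^2)w^6$. Hence
\begin{equation}\label{eq:X}
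\nabla X\ge w^2,\qquad\tfrac12\dv X-\nabla X\ge\tfrac12w^2,\qquad
-\tfrac12\Delta\dv X\ge R^{-2}w^4,
\end{equation}
the first two in the sense of matrices. Summing over repeated indexes, we define
the real quadratic forms
\begin{gather*}
\mathcal K(G)=2\int\partial_lX_k\,\overline G_lG_k,\qquad
\mathcal V(v)=-\int\big(\tfrac12\Delta\dv X+X\cdot\nabla V\big)|v|^2,\\
\mathcal T(G)=\int\big(\tfrac12\dv X\,|G|^2-\partial_lX_k\,G_lG_k\big).
\end{gather*}
The same letters with two arguments denote the associated symmetric $\R$-bilinear
forms.

\begin{proposition}\label{prop:mom}
For every finite energy solution the function
\[
M(t)=\int X\cdot\big(\Im(\overline\psi D\psi)+E\times B\big)dx
\]
coincides a.e.\ with a Lipschitz function, and
\begin{equation}\label{eq:mom}
\dot M=\mathcal K(D\psi)+\mathcal V(\psi)+\mathcal T(E)+\mathcal T(B).
\end{equation}
\end{proposition}

For smooth solutions this is a computation. For finite energy solutions the
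Lorentz force $J\times B$ is not a priori integrable, and we give the proof in
Appendix \ref{app:mom}.

\section{Effective virial functional}\label{sec:virial}

The right hand side of \eqref{eq:mom} contains terms of order $0$ and $1$ in
$(\Pi,\eta,\tE)$. We show that, up to admissible errors and a term with a good
sign, they form a time derivative.

Since $\int\rho_0=|z|^2=\sum_js_j$, the multipole expansion gives
\begin{equation}\label{eq:multi}
\Big|\partial_x^\alpha\Big(E_0-\frac{|z|^2x}{4\pi|x|^3}\Big)\Big|
\lesssim|z|^2|x|^{-3-|\alpha|}\qquad\text{for }|x|\ge1,\ |\alpha|\le1 .
\end{equation}
The derivatives of this difference in the $s_j$ satisfy the same bound without the
factor $|z|^2$. The Coulomb term is parallel to $X$, so it does not contribute to
$E_0\times X$. Hence $\curl(E_0\times X)$ decays like $|x|^{-4}$ and has integral
zero. For $\Xi:=\rho_0X+\curl(E_0\times X)$ we get, using \eqref{eq:Z},
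\begin{equation}\label{eq:Xi}
\|\jx^2\Xi\|_2\le C_R\epsilon^2,\qquad\|\jx^2\partial_t\Xi\|_2\le C_R\epsilon^2h .
\end{equation}
Let $\Lambda=X\cdot\nabla+\frac12\dv X$ and $\nu=\|\jx^{-2}\tA\|_2$. We set
$\mathcal M=M-M_1-M_2$, where
\[
M_1=\Im(\Phi,\Lambda\Phi)+2\Im(\eta,\Lambda\Phi),\qquad
M_2=-\frac1{1+\nu^2}\int\tA\cdot\Xi\,dx .
\]
Both $M_1$ and $M_2$ are Lipschitz in $t$. Each $Q_j(z_j)$ is a real function times
a constant, so $\Im(Q_j,\Lambda Q_j)=0$. Therefore
\begin{equation}\label{eq:M12}
|M_1|\lesssim|\bZ|+\epsilon\|\eta\|_\loc,\qquad|M_2|\le C_R\epsilon^2\min(1,\nu).
\end{equation}

\begin{proposition}\label{prop:vir}
There is a constant $C_*>0$, independent of $R$, such that for every $R\ge1$ and
$\epsilon$ small enough, depending only on $V$ and $R$,
\begin{equation}\label{eq:vir}
\dot{\mathcal M}\ge\tfrac14g^2-C_*Y^2 .
\end{equation}
\end{proposition}

Up to a common factor of modulus one, $\psi$ and $D\psi$ are equal to $\Phi+\eta$
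and $\nabla\Phi+\Pi$. So \eqref{eq:mom} reads
\begin{equation}\label{eq:split}
\dot M=\mathcal K(\Pi)+\mathcal V(\eta)+\mathcal T(\tE)+\mathcal T(B)+L_1+L_2,
\end{equation}
where
\begin{align*}
L_1&=\mathcal K(\nabla\Phi)+2\mathcal K(\nabla\Phi,\Pi)+\mathcal V(\Phi)
+2\mathcal V(\Phi,\eta),\\
L_2&=\mathcal T(E_0)+2\mathcal T(E_0,\tE).
\end{align*}

\begin{lemma}\label{lem:L1}
We have
\[
L_1=\dot M_1+\int\rho_0X\cdot\nabla W-\int(\rho-|\eta|^2)X\cdot E_0
+O(Y^2+gY+\epsilon g^2).
\]
\end{lemma}
\begin{proof}
We have $\Pi=\nabla\eta-\im\tA\Phi-\im\tA\eta$, and
$\mathcal K(\nabla Q_j,\im\tA Q_j)=0$ because $Q_j$ has constant phase. By Lemma
\ref{lem:pot} it follows that
$\mathcal K(\nabla\Phi,\Pi)=\mathcal K(\nabla\Phi,\nabla\eta)+O(gY)$. Let
\[
S(v)=\mathcal K(\nabla v)+\mathcal V(v)+\int X\cdot E_0|v|^2 .
\]
Since $|\Phi|^2+2\Re(\overline\Phi\eta)=\rho-|\eta|^2$, we obtain
\begin{equation}\label{eq:L1a}
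L_1=S(\Phi)+2S(\Phi,\eta)-\int(\rho-|\eta|^2)X\cdot E_0+O(gY).
\end{equation}
For $v\in\Sigma$, integration by parts gives $S(v)=2\Re((H+U)v,\Lambda v)$. The
polarized identity extends by density to the pair $\Phi\in\Sigma$, $\eta\in H^1$.
The operator $\Lambda$ is antisymmetric, so $\Im(v,\Lambda v')$ is symmetric in
$v,v'$. Hence, by \eqref{eq:u} and the definition of $\mathcal R$,
\begin{equation}\label{eq:L1b}
\begin{aligned}
\dot M_1&=2\Im(\partial_tu,\Lambda\Phi)+2\Im(\partial_t\Phi,\Lambda\eta)\\
&=S(\Phi)+2S(\Phi,\eta)+2\Re(F(u),\Lambda\Phi)+2\Re(\Lambda\mathcal R,\eta).
\end{aligned}
\end{equation}
By Lemma \ref{lem:mod} and $Y\lesssim\epsilon$,
\[
|(F(\eta),\Lambda\Phi)|+|(\Lambda\mathcal R,\eta)|\lesssim\epsilon hY
\lesssim Y^2+gY+\epsilon g^2 .
\]
It remains to consider $F(\Phi)=2\im\tA\cdot\nabla\Phi+|\tA|^2\Phi+W\Phi$. The
first term contributes $O(g|\bZ|)$, since
$\Re(\im\tA\cdot\nabla Q_j,\Lambda Q_j)=0$. The second contributes
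$O(\epsilon^2g^2)$. For the third,
\[
2\Re(W\Phi,\Lambda\Phi)=-\int|\Phi|^2X\cdot\nabla W
=-\int\rho_0X\cdot\nabla W+O(g|\bZ|).
\]
We conclude by comparing \eqref{eq:L1a} and \eqref{eq:L1b}. On $X$ we have used
only $|X|\le|x|$ and the bounds on its derivatives, so the constants do not depend
on $R$.
\end{proof}

\begin{lemma}\label{lem:L2}
We have
\[
L_2=\int\rho\,X\cdot E_0+\int\rho_0X\cdot\tE
-\int\partial_t\tA\cdot\curl(E_0\times X).
\]
\end{lemma}
\begin{proof}
Since $X$ and $E_0$ are curl free and $\dv E_0=\rho_0$,
\[
(\dv X)E_0-2(E_0\cdot\nabla)X=\rho_0X-\nabla(X\cdot E_0)+\curl(E_0\times X).
\]
All terms are in $L^2$. So for real $G\in L^2$ with $\dv G\in L^2$,
\[
2\mathcal T(E_0,G)=\int\rho_0X\cdot G+\int(\dv G)X\cdot E_0
+\int\mathcal PG\cdot\curl(E_0\times X).
\]
For $G=E_0$ this gives $\mathcal T(E_0)=\int\rho_0X\cdot E_0$. For $G=\tE$ we have
$\dv G=\rho-\rho_0$ and $\mathcal PG=-\partial_tA$. We may replace $\partial_tA$ by
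$\partial_t\tA$ because $\curl(E_0\times X)$ has integral zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vir}]
We add the two lemmas and use $\tE+\nabla W=-\partial_t\tA$. This gives
\begin{equation}\label{eq:L12}
L_1+L_2=\dot M_1-\int\partial_t\tA\cdot\Xi+\int X\cdot E_0|\eta|^2
+O(Y^2+gY+\epsilon g^2).
\end{equation}
By \eqref{eq:multi}, $X\cdot E_0\ge0$ outside a ball which depends only on $V$: the
bound charge repels $\eta$. So $\int X\cdot E_0|\eta|^2\ge-CY^2$. Next,
\[
\dot M_2+\int\partial_t\tA\cdot\Xi
=\frac{\nu^2}{1+\nu^2}\int\partial_t\tA\cdot\Xi
+\frac{\partial_t(\nu^2)}{(1+\nu^2)^2}\int\tA\cdot\Xi
-\frac1{1+\nu^2}\int\tA\cdot\partial_t\Xi .
\]
Lemma \ref{lem:pot} gives $\nu\lesssim g$ and $|\partial_t(\nu^2)|\lesssim\nu g$.
By \eqref{eq:Xi} the first two terms on the right are at most $C_R\epsilon^2g^2$ in
absolute value. The third is at most
\[
C_R\epsilon^2h\min(1,g)\le C_R\epsilon^2(gY+2g^2).
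\]
This is where the factor $(1+\nu^2)^{-1}$ is needed. Finally, by \eqref{eq:X} and
$|X\cdot\nabla V|\lesssim\jx^{-8}$, the sum of the first four terms in
\eqref{eq:split} is at least $\frac12g^2-CY^2$. Altogether
\[
\dot{\mathcal M}\ge\tfrac12g^2-C(Y^2+gY)-C_R\epsilon(g^2+Y^2),
\]
with $C$ independent of $R$, and \eqref{eq:vir} follows.
\end{proof}

\section{Dispersion}\label{sec:disp}

Theorem \ref{thm:main} will be deduced in Sect. \ref{sec:asym} from the following
result.

\begin{theorem}[Main Estimate]\label{thm:est}
There are $R\ge1$, $\epsilon_0>0$ and $C>0$, depending only on $V$, such that every
finite energy solution on $[0,\infty)$ with $\epsilon\le\epsilon_0$ satisfies
\[
\int_0^\infty(g^2+Y^2)\,dt\le
C\sup_{t\ge0}\big(\epsilon^2+\|D\psi\|_2^2+\|E\|_2^2+\|B\|_2^2\big).
\]
\end{theorem}

By \eqref{eq:M12}, $|X|\le2R$ and $Y\lesssim\epsilon$, this is a consequence of the
next proposition. For a bounded interval $I=[T_1,T_2]$ on which the solution is
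defined we write
\[
\|f\|_I=\|f\|_{L^2(I)},\qquad\beta_I=Y(T_1)+\sup_{I\cap[T_2-R,T_2]}Y .
\]

\begin{proposition}\label{prop:est}
There are $R$, $\epsilon_0$ and $C$, depending only on $V$, such that for
$\epsilon\le\epsilon_0$ and for all $T_1<T_2$ outside a null set
\begin{equation}\label{eq:est}
\|g\|_I^2+\|Y\|_I^2\le C\big(|\mathcal M(T_1)|+|\mathcal M(T_2)|+\beta_I^2\big).
\end{equation}
\end{proposition}
\begin{proof}
The left hand side is finite. By Proposition \ref{prop:vir},
\begin{equation}\label{eq:gI}
\|g\|_I^2\le4|\mathcal M(T_1)|+4|\mathcal M(T_2)|+4C_*\|Y\|_I^2 .
\end{equation}
By Lemmas \ref{lem:cont} and \ref{lem:fgr} below, for every $\delta>0$ and all
large $R$,
\[
\|Y\|_I\le(\delta+C_\delta R^{-1/2})\|g\|_I
+C_{\delta,R}\big(\epsilon\|g\|_I+\epsilon\|Y\|_I+\beta_I\big).
\]
We fix first $\delta=(24\sqrt{C_*})^{-1}$, then $R$ with
$C_\delta R^{-1/2}\le\delta$, and then $\epsilon_0$ so small that Proposition
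\ref{prop:vir} applies and $C_{\delta,R}\epsilon_0\le\min(\delta,1/2)$. Then
$\|Y\|_I\le6\delta\|g\|_I+C\beta_I$. So the last term in \eqref{eq:gI} is at most
$\frac12\|g\|_I^2+C\beta_I^2$, and \eqref{eq:est} follows.
\end{proof}

\subsection{The two estimates used in Proposition \ref{prop:est}}

We fix $\chi(x)=\chi_1(x/R)$, where $\chi_1\in C_c^\infty(\ball_2)$ is real and
equal to $1$ on $\ball_1$. The errors below contain $h$, hence $g^2$, which is not
bounded by a fixed multiple of $g$. We deal with this by an elementary remark.

\begin{lemma}\label{lem:sat}
Let $0\le k\in L^1(\R)$ and $c>0$. Suppose that $y,y_0\ge0$ satisfy on $I$ both
$y\le c\epsilon$ and $y\le y_0+\epsilon\,k*(1_Ih)$. Then
\[
\|y\|_I\le\|y_0\|_I+C(c,\|k\|_{L^1})\,\epsilon\,(\|g\|_I+\|Y\|_I).
\]
\end{lemma}
\begin{proof}
We have $y\le y_0+\epsilon\,k*(1_I(Y+g))+\epsilon\min(c,k*(1_Ig^2))$. The square of
the minimum is at most $c\,k*(1_Ig^2)$, whose integral is
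$c\|k\|_{L^1}\|g\|_I^2$. For the middle term we use Young's inequality.
\end{proof}

\subsubsection{The continuous modes}

Let $P_c$ be the orthogonal projection onto $\{\phi_1,\dots,\phi_n\}^\perp$. It
preserves the Schwartz space. We quote the local decay estimate of Jensen and Kato
\cite{JK}.

\begin{theorem}\label{thm:JK}
Under {\rm(H1)--(H2)},
$\|\jx^{-3}e^{\im tH}P_c\jx^{-3}\|_{L^2\to L^2}\lesssim\langle t\rangle^{-3/2}$.
\end{theorem}

\begin{lemma}\label{lem:v}
Let $v=P_cv$ be a Schwartz function, $v(t)=e^{\im tH}v$ and
$v_\tau=\int_0^\infty e^{-\im\tau t}v(t)dt$. Then
\[
\|\jx^{-3}v(t)\|_{H^2}\lesssim\langle t\rangle^{-3/2},\qquad
\sup_{\tau\in\R}\|v_\tau\|_{L^2(\ball_{2R})}\lesssim R^{1/2}.
\]
\end{lemma}
\begin{proof}
The first bound follows from Theorem \ref{thm:JK}, applied to $v$ and $Hv$, and
from elliptic regularity. It implies $|v_\tau(x)|\lesssim\jx^3$ uniformly in
$\Im\tau\le0$. For $\Im\tau<0$ we have $v_\tau=\im(H-\tau)^{-1}v$, and so
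$v_\tau=(-\Delta-\tau)^{-1}(\im v-Vv_\tau)$. The kernel of $(-\Delta-\tau)^{-1}$ is
bounded by $(4\pi|x-y|)^{-1}$, and $|\im v-Vv_\tau|\lesssim\jx^{-4}$. Hence
$|v_\tau(x)|\lesssim\jx^{-1}$. By continuity this holds also for real $\tau$.
\end{proof}

\begin{lemma}\label{lem:cont}
For every $\delta>0$ and $R\ge1$,
\[
\big\|\|\eta\|_\loc\big\|_I\le(\delta+C_\delta R^{-1/2})\|g\|_I
+C_{\delta,R}\big(\epsilon\|g\|_I+\epsilon\|Y\|_I+\beta_I\big).
\]
\end{lemma}
\begin{proof}
We first reduce to finitely many linear functionals of $\eta$. Consider the norm
$\|f\|_\sharp=\|\jx^{-2}\nabla f\|_{3/2}+|(\theta,f)|$. For $r\ge1$ let $f_r$ be the
mean of $f$ on $\ball_r$. The Sobolev--Poincar\'e inequality gives
$\|f-f_r\|_{L^3(\ball_r)}\lesssim r^2\|f\|_\sharp$. Hence
$|f_r|\lesssim r^2\|f\|_\sharp$ and
$\|f\|_{L^2(\ball_r)}\lesssim r^{7/2}\|f\|_\sharp$. By this and Rellich's theorem,
the unit ball of $\|\cdot\|_\sharp$ is precompact for the Hilbert norm
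$\|\cdot\|_\loc$. Expansions in an orthonormal basis converge uniformly on
precompact sets, and we can choose the basis in $C_c^\infty$. On the other hand, by
\eqref{eq:dev} and Lemma \ref{lem:pot},
\[
\|\jx^{-2}\nabla\eta\|_{3/2}\le\|\jx^{-1}\|_6\|\jx^{-1}\Pi\|_2
+\|\jx^{-2}\tA\|_6\|u\|_2\lesssim g .
\]
Since $\eta=P_c\eta$, we conclude that there are finitely many Schwartz functions
$v^l=P_cv^l$, which depend on $\delta$ but not on $R$, such that
\begin{equation}\label{eq:Ehr}
\|\eta\|_\loc\le\delta g+\sum_l|(v^l,\eta)| .
\end{equation}

Let $v$ be one of them. By \eqref{eq:eta} and \eqref{eq:dev},
$(\im\partial_t-H)(\chi\eta)=f_1+f_2$ with
\[
f_1=2\nabla\chi\cdot\Pi+(\Delta\chi)\eta,\qquad
f_2=\chi(U\eta+F(u)+\mathcal R)+2\im\nabla\chi\cdot\tA u .
\]
Both are supported in $\ball_{2R}$. By \eqref{eq:gY}, Lemma \ref{lem:pot} and
\eqref{eq:mod},
\[
\|f_1\|_2\lesssim R^{-1}g,\qquad\|\jx^3f_2\|_{H^{-2}}\le C_R\epsilon h .
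\]
For $t\in I$ the Duhamel formula gives
\begin{align*}
(v,\eta(t))={}&((1-\chi)v,\eta(t))+(v(t-T_1),\chi\eta(T_1))\\
&-\im\int_{T_1}^t(v(t-t'),f_1(t'))dt'-\im\int_{T_1}^t(v(t-t'),f_2(t'))dt'.
\end{align*}
The first term is $O(R^{-1}g)$, since $v$ decays rapidly and
$\|\eta\|_\loc\le Rg$. By Lemma \ref{lem:v} the second has norm at most
$C_R\beta_I$ in $L^2(I)$. The third is a convolution in time. By Plancherel's
theorem and Lemma \ref{lem:v}, its norm in $L^2(I)$ is at most
\[
\sup_{\tau\in\R}\|v_\tau\|_{L^2(\ball_{2R})}\,\|f_1\|_{L^2(I,L^2)}
\lesssim R^{-1/2}\|g\|_I .
\]
The fourth is at most $C_R\epsilon\,\langle\cdot\rangle^{-3/2}*(1_Ih)$ in absolute
value. Since also $|(v,\eta)|\lesssim\epsilon$, we can apply Lemma \ref{lem:sat} to
$y=|(v,\eta)|$. We insert the result in \eqref{eq:Ehr}.
\end{proof}

\subsubsection{The discrete modes and the Fermi Golden Rule}

\begin{lemma}\label{lem:fgr}
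For all $R$ larger than a constant depending only on $V$,
\[
\big\||\bZ|\big\|_I\le CR^{-1/2}\|g\|_I
+C_R\big(\epsilon\|g\|_I+\epsilon\|Y\|_I+\beta_I\big).
\]
\end{lemma}
\begin{proof}
We have $J=2\Im(\overline\Phi\nabla\Phi+\overline\eta\nabla\Phi+\overline u\Pi)$.
The $\phi_l(s_l)$ are real and equal to $\phi_l+O(\epsilon^2)$ in $\Sigma$. So, in
the notation of \eqref{eq:Jjk},
\begin{equation}\label{eq:Jexp}
\Big\|J-\sum_{l<m}2\Im(Z_{lm})J_{lm}\Big\|_{L^1(\ball_{2R})}\lesssim\epsilon(Y+g).
\end{equation}
Fix $j<k$, write $\omega=\omega_{jk}$, and set
\[
G(x)=\int_{S^2}e^{\im\omega\sigma\cdot x}\Big(\widehat J_{jk}(\omega\sigma)
-\big(\sigma\cdot\widehat J_{jk}(\omega\sigma)\big)\sigma\Big)d\sigma .
\]
Then $\dv G=0$ and $\curl\curl G=\omega^2G$. By stationary phase,
$|G|+|\nabla G|\lesssim\jx^{-1}$. Since $J_{jk}$ is real, $\int G\cdot J_{jk}\,dx$
is the square \eqref{eq:Gamma}; the dot product is bilinear here. So the numbers
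$\gamma_{lm}=\int\chi G\cdot J_{lm}\,dx$ satisfy
\[
|\gamma_{lm}|\lesssim1,\qquad\gamma_{jk}=\Gamma_{jk}+O(R^{-1}).
\]
Consider the Lipschitz function
\[
p(t)=\int\chi\big(G\cdot\tE+\im\omega^{-1}\curl G\cdot B\big)dx,\qquad
|p|\lesssim R^{1/2}g .
\]
By \eqref{eq:Maxwell} we have $\partial_t\tE=\curl B-J-\partial_tE_0$ and
$\partial_tB=-\curl\tE$. Therefore
\begin{align*}
\dot p+\im\omega p={}&-\int\chi G\cdot(J+\partial_tE_0)\\
&+\int\Big((\nabla\chi\times G)\cdot B
-\im\omega^{-1}(\nabla\chi\times\curl G)\cdot\tE\Big).
\end{align*}
The coefficients of $B$ and $\tE$ in the second line are $O(R^{-2})$ and supported
in $\ball_{2R}$, so that line is $O(R^{-1/2}g)$. By \eqref{eq:Z},
$\|\partial_tE_0\|_\infty\lesssim\epsilon^2h$. Using \eqref{eq:Jexp} we obtain
\begin{equation}\label{eq:p}
\Big|\dot p+\im\omega p-\im\sum_{l<m}\gamma_{lm}(Z_{lm}-\overline Z_{lm})\Big|
\le CR^{-1/2}g+C_R\epsilon h .
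\end{equation}

Let $T_1\le t\le T_2-R$. We evaluate the expression inside the absolute value at
time $t+\tau$, multiply it by $e^{\im\omega\tau}$, and average over
$\tau\in[0,R]$. The terms containing $p$ give
\[
R^{-1}\big(e^{\im\omega R}p(t+R)-p(t)\big)=O\big(R^{-1/2}(g(t)+g(t+R))\big).
\]
In the sum we use \eqref{eq:Z}, in the form
\[
Z_{lm}(t+\tau)=e^{-\im\omega_{lm}\tau}Z_{lm}(t)+O\Big(\epsilon^2\int_t^{t+R}h\Big).
\]
By (H3), the averages of $e^{\im(\omega\pm\omega_{lm})\tau}$ are all $O(R^{-1})$,
except the one which multiplies $Z_{jk}(t)$. That one equals $1$. Hence
\begin{align*}
\Gamma_{jk}|Z_{jk}(t)|\le{}&CR^{-1}|\bZ(t)|
+CR^{-1/2}\Big(g(t)+g(t+R)+\frac1R\int_t^{t+R}g\Big)\\
&+C_R\epsilon\int_t^{t+R}h .
\end{align*}
By (H4) we can divide by $\Gamma_{jk}$. We sum over $j<k$ and, for large $R$,
absorb the first term on the right. Since $|\bZ|\lesssim\epsilon$, Lemma
\ref{lem:sat} applies to $y=|\bZ|1_{[T_1,T_2-R]}$ and gives the required bound on
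this interval. The rest of $I$ contributes at most $R^{1/2}\beta_I$.
\end{proof}

Proposition \ref{prop:est} and Theorem \ref{thm:est} are now proved, and $R$ is
fixed from here on.

\subsection{Proof of the asymptotics \eqref{eq:as1}--\eqref{eq:as2}}
\label{sec:asym}

By Theorem \ref{thm:est}, $g$ and $Y$ belong to $L^2(0,\infty)$. The function
$\eta$ is bounded in $H^1$ and, by \eqref{eq:eta}, Lipschitz for $\|\cdot\|_*$. So
it is uniformly continuous for $\|\cdot\|_\loc$. Thus $Y$ is uniformly continuous,
and
\[
Y(t)\to0,\qquad\eta(t)\rightharpoonup0\ \text{ in }H^1 .
\]
For $v\in C_c^\infty$, the components of $(v,\nabla A)$ and $(v,\partial_tA)$ are
Lipschitz in $t$. They are square integrable by Lemma \ref{lem:pot}, so they tend
to $0$. Hence $(A,\partial_tA)\rightharpoonup0$ in $\dot H^1\times L^2$, and in
particular $a(t)\to0$.

Next we show that $|z|$ has a limit. Let
\[
q:=\epsilon^2-\|\eta\|_2^2=\|\Phi\|_2^2+2\Re(\eta,\Phi)=|z|^2+O(Y).
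\]
The operators $H+U$ and $F$ are symmetric. So, computing as in \eqref{eq:L1b},
\[
\dot q=2\Re(\partial_tu,\Phi)+2\Re(\partial_t\Phi,\eta)
=-2\Im(F(\eta),\Phi)+2\Im(\mathcal R,\eta).
\]
By Lemma \ref{lem:mod}, $|\dot q|\lesssim hY\lesssim g^2+Y^2$, which is integrable.
Thus $|z|^2$ has a limit $s_+\in[0,\epsilon^2]$. Since $z$ is continuous and
$z_jz_k\to0$ for $j\ne k$, there is $j_0$ such that $s_{j_0}\to s_+$ and $z_j\to0$
for $j\ne j_0$.

If $s_+=0$ we take $\vartheta=e_{j_0}t$. If $s_+>0$, for large $t$ we write
$z_{j_0}=|z_{j_0}|e^{\im\alpha}$ with $\alpha$ continuous, and take
$\vartheta=-\alpha-b$. Then
\[
\dot\vartheta=e_{j_0}(s_{j_0})-\Im(\mu_{j_0}/z_{j_0})-\dot b .
\]
By \eqref{eq:mod}, $\int_t^{t+1}|\mu|\to0$. Also $\dot b\to0$, because
$\rho-\rho_0\rightharpoonup0$ in $L^{6/5}$. This proves the claim on $\vartheta$.

In both cases
\[
e^{\im\vartheta}\psi=e^{\im(a\cdot x+b+\vartheta)}\Phi
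+e^{\im(a\cdot x+b+\vartheta)}\eta .
\]
The first term converges to $Q_+$ in $H^1$, and the second converges weakly to
$0$. This gives \eqref{eq:as1}. By \eqref{eq:dev} and Lemma \ref{lem:pot},
\[
\|\eta\|_{H^1(\ball_r)}+\|A-a\|_{H^1(\ball_r)}+\|\partial_tA\|_{L^2(\ball_r)}
\le C_r(1+\|\psi\|_3)\,g\in L^2(0,\infty).
\]
Since $a\to0$, we get \eqref{eq:as2}. Theorem \ref{thm:main} is proved. \qed

\subsection{Proof of Theorem \ref{thm:trans}}

Fix $j\ge2$ and $\epsilon$, and set $Q=Q_j(\epsilon)$.

\begin{lemma}\label{lem:alt}
Suppose that a finite energy solution satisfies $\|\psi\|_2\le\epsilon$ and
$\En(t)\le\En_j(\epsilon^2)$ for all $t\ge0$. Then one of the following holds.
\begin{itemize}
\item[(i)] $j_0<j$ and $s_+>0$.
\item[(ii)] $Q_+=Q$, $\En(t)\to\En_j(\epsilon^2)$, the convergence in
\eqref{eq:as1} is strong, and $\mathcal M(t)\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:as1} and Lemma \ref{lem:exist},
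\[
\En_{j_0}(s_+)\le\liminf_{t\to\infty}\En(t)\le\En_j(\epsilon^2)<0 ,
\]
so $s_+>0$. For $s>0$, $\En_k(s)$ is strictly decreasing in $s$ and strictly
increasing in $k$. So if $j_0\ge j$ we must have $j_0=j$, $s_+=\epsilon^2$ and
$\En(t)\to\En_j(\epsilon^2)$. Then $e^{\im\vartheta}\psi\to Q$ in $L^2$. Also, the
weakly convergent triple $(\sqrt2e^{\im\vartheta}D\psi,E,B)$ loses no $L^2$ norm in
the limit, so it converges strongly. This gives strong convergence in $\XX$. Since
$Q$ is real, $M(t)\to0$. Finally $M_1,M_2\to0$ by \eqref{eq:M12}, because $Y\to0$
and $\nu\lesssim\|\nabla A\|_2\to0$.
\end{proof}

The first sentence of claim (1) follows at once. To prove the second, let $v$ be
the normalized projection of $\phi_1$ onto $Q^\perp$. It is real, and
$v=\phi_1+O(\epsilon^2)$ in $\Sigma$. For $\sigma\in[0,1]$ consider the data
\[
\big(\sqrt{1-\sigma}\,Q+\im\sqrt\sigma\,\epsilon v,\ 0,\ 0\big).
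\]
Their density is $(1-\sigma)Q^2+\sigma\epsilon^2v^2$ and their charge is
$\epsilon^2$. Their energy is a polynomial in $\sigma$, whose derivative at $0$ is
\[
\epsilon^2\Big(\big(v,(H+(-\Delta)^{-1}Q^2)v\big)-e_j(\epsilon^2)\Big)
=\epsilon^2\big(e_1-e_j+O(\epsilon^2)\big)<0 .
\]
So for small $\sigma>0$ the solutions $(\psi^\sigma,A^\sigma)$ given by Lemma
\ref{lem:exist} have $\sup_t\En(t)<\En_j(\epsilon^2)$. This proves claim (1).

We turn to claim (2). For a solution as in Lemma \ref{lem:alt} consider the
continuous function $\kappa(t)=|(\phi_j,\psi(t))|$. Its limit is $O(\epsilon^3)$ in
case (i), and it is $|(\phi_j,Q)|=\epsilon+O(\epsilon^3)$ in case (ii). We take
$\epsilon_0$ so small that these numbers are less than $\epsilon/4$ and larger than
$3\epsilon/4$ respectively. Then for small $\sigma$ there is a first time
$T_\sigma>0$ at which $|(\phi_j,\psi^\sigma)|=\epsilon/2$.

By Lemma \ref{lem:exist}, along a sequence $\sigma\to0$ we have
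$T_\sigma\to T_*\in[0,\infty]$, and $(\psi^\sigma,A^\sigma)(T_\sigma+\cdot)$
converges to a finite energy solution $(\psi,A)$ on $\R$. If $T_*<\infty$, its state
at time $-T_*$ is $(Q,0,0)$, and for $t<-T_*$ we replace it by the stationary orbit
through this state. In all cases we obtain a finite energy solution on $\R$ with
\[
\|\psi\|_2\le\epsilon,\qquad\En(t)\le\En_j(\epsilon^2),\qquad
\kappa(0)=\epsilon/2,\qquad\kappa(t)\ge\epsilon/2\ \text{ for }t\le0 .
\]
We apply Lemma \ref{lem:alt} in both time directions. As $t\to-\infty$ case (i) is
excluded by the last inequality, so (ii) holds.

Suppose that (ii) holds also as $t\to+\infty$. Then the right hand side of
\eqref{eq:est} tends to $0$ as $T_1\to-\infty$ and $T_2\to+\infty$, so $g=Y=0$ a.e.
Hence $A=0$ and $\eta=0$, and by \eqref{eq:Z} the $s_k$ are constant. Thus
$\psi(t)$ is equal to $Q$ up to a phase for all $t$, which contradicts
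$\kappa(0)=\epsilon/2$. So (i) holds as $t\to+\infty$. \qed

\appendix

\section{Appendix: proof of the formula \eqref{eq:mom}}\label{app:mom}

We work on a time interval of length at most $1$, and here constants may depend on
the solution and on $R$. Let $\delta_yf(x)=f(x-y)-f(x)$. We first gain some
regularity by Strichartz estimates on short intervals. This device is due to Koch
and Tzvetkov \cite{KTz} and was applied to MS by Nakamura and Wada \cite{NW}.

\begin{lemma}\label{lem:reg}
Every finite energy solution satisfies, for $|y|\le1$,
\[
\|\delta_y\psi\|_{L^2_tL^6}\lesssim|y|^{4/9},\qquad
\|\delta_yA\|_{L^2_tL^3}\lesssim|y|^{11/18}.
\]
\end{lemma}
\begin{proof}
Let $P_\lambda$, $\lambda=2,4,8,\dots$, be Littlewood--Paley projections. We use
the homogeneous and inhomogeneous Strichartz estimates of \cite{KT}. For the
Schr\"odinger equation they hold for the pairs $2/p+3/q=3/2$, $2\le q\le6$. For the
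half wave equations at frequency $\lambda$ they hold for the pairs $1/p+1/q=1/2$,
$2\le q<\infty$, and each pair used costs a factor $\lambda^{1-2/q}$.

Suppose that $A\in L^2_tL^r$ for some $6\le r<\infty$. We have
$(\im\partial_t+\Delta)\psi-2\im A\cdot\nabla\psi\in L^\infty_tL^2$. We estimate
$A\cdot\nabla\psi$ in the norm dual to the pair $1/p=3/(2r)$, $1/q=1/2-1/r$. On an
interval $I'$ of length $\ell$ this gives
\[
\|P_\lambda\psi\|_{L^2(I',L^6)}\lesssim\lambda^{-1}+\ell
+\ell^{\frac12-\frac3{2r}}\|A\|_{L^2(I',L^r)} .
\]
We sum the squares over $O(1/\ell)$ intervals, with $\ell=\lambda^{-2r/(2r-3)}$,
and get
\begin{equation}\label{eq:A1}
\|P_\lambda\psi\|_{L^2_tL^6}\lesssim\ell^{-\frac12}\lambda^{-1}
+\ell^{\frac12-\frac3{2r}}\lesssim\lambda^{-\frac{r-3}{2r-3}} .
\end{equation}
By Bernstein's inequality, $\psi\in L^2_tL^m$ for $6\le m<4r-6$. Since
$|J|\le2|\psi||D\psi|$, it follows that $J\in L^2_tL^{2m/(m+2)}$. We estimate $J$
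in the norm dual to the wave pair $(m,2m/(m-2))$, which costs $\lambda^{2/m}$. This
gives
\begin{equation}\label{eq:A2}
\|P_\lambda A\|_{L^2_tL^q}\lesssim\lambda^{1-\frac2q}\lambda^{-1}
(1+\lambda^{\frac2m})\lesssim\lambda^{\frac2m-\frac2q},\qquad2\le q<\infty .
\end{equation}
In particular $A\in L^2_tL^q$ for $6\le q<m$.

We start from $r=6$ and take $m=16$, which gives $A\in L^2_tL^{15}$. We repeat the
argument with $r=15$ and $m=36$. Then \eqref{eq:A1} and \eqref{eq:A2} give
$\|P_\lambda\psi\|_{L^2_tL^6}\lesssim\lambda^{-4/9}$ and
$\|P_\lambda A\|_{L^2_tL^3}\lesssim\lambda^{-11/18}$. At frequency $\lambda$ the
operator $\delta_y$ contributes a factor $\min(1,\lambda|y|)$, and the low
frequencies contribute $O(|y|)$. Summing over $\lambda$ we get the lemma.
\end{proof}

We now use the commutator argument of Constantin, E and Titi \cite{CET}. Let $f'$
denote the convolution of $f$ with a standard mollifier supported in
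$\ball_{1/\lambda}$. Set $[f_1,f_2]=(f_1f_2)'-f_1'f_2'$. This is the average of
$\delta_yf_1\,\delta_yf_2$ against the mollifier, minus the product of the averages
of $\delta_yf_1$ and $\delta_yf_2$. Also, $\nabla A'$ is the integral of
$\delta_yA$ against the gradient of the mollifier. So Lemma \ref{lem:reg} gives
\begin{equation}\label{eq:comm}
\begin{gathered}
\|[A,\psi]\|_{L^1_tL^2}\lesssim\lambda^{-19/18},\qquad
\|[\overline\psi,\nabla\psi]\|_{L^2_tL^{3/2}}\lesssim\lambda^{-4/9},\\
\|B'\|_{L^2_tL^3}\lesssim\lambda^{7/18}.
\end{gathered}
\end{equation}
Let $\mathcal D=\nabla-\im A'$, $\rho_\lambda=|\psi'|^2$ and
$J_\lambda=2\Im(\overline{\psi'}\mathcal D\psi')$. We write $o(1)$ for functions
which are bounded in $L^\infty_tL^2$ and tend to $0$ in $L^2$ for each $t$ as
$\lambda\to\infty$. Since $\psi'\to\psi$ in $L^2\cap L^6$ and
$(A',A_0')\to(A,A_0)$ in $L^6$, we have
\begin{gather*}
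\im\partial_t\psi'=-\mathcal D\cdot\mathcal D\psi'+(V+A_0')\psi'+f,\qquad
f=2\im\dv[A,\psi]+o(1),\\
\rho'-\rho_\lambda=o(1),\qquad J'-J_\lambda=2\Im[\overline\psi,\nabla\psi]+o(1).
\end{gather*}
The functions $\psi',E',B'$ are Lipschitz in $t$ with values in every $H^k$. A
direct computation from the equation for $\psi'$ and from the mollified equations
\eqref{eq:Maxwell} gives
\begin{align*}
\partial_t\Im(\overline{\psi'}\mathcal D_k\psi')={}&
-2\partial_l\Re(\overline{\mathcal D_l\psi'}\mathcal D_k\psi')
+\tfrac12\partial_k\Delta\rho_\lambda-\rho_\lambda\partial_kV\\
&+(\rho_\lambda E'+J_\lambda\times B')_k
+2\Re(\overline f\mathcal D_k\psi')-\partial_k\Re(\overline f\psi'),\\
\partial_t(E'\times B')_k={}&\partial_l(E'_lE'_k+B'_lB'_k)
-\tfrac12\partial_k(|E'|^2+|B'|^2)\\
&-(\rho'E'+J'\times B')_k .
\end{align*}
We add these identities, multiply by $X_k$ and integrate. The result is
\eqref{eq:mom} for $(\psi',\mathcal D\psi',E',B')$, with the additional term
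\[
\Re\big(f,2X\cdot\mathcal D\psi'+(\dv X)\psi'\big)
-\int X\cdot\big((\rho'-\rho_\lambda)E'+(J'-J_\lambda)\times B'\big).
\]
The function $2X\cdot\mathcal D\psi'+(\dv X)\psi'$ is $O(1)$ in $L^\infty_tL^2$ and
$O(\lambda)$ in $L^\infty_tH^1$. So the $o(1)$ terms contribute a quantity which
tends to $0$ in $L^1_t$. By \eqref{eq:comm}, the two commutators contribute in
$L^1_t$ at most a constant times
\[
\lambda\cdot\lambda^{-19/18}+\lambda^{-4/9}\lambda^{7/18}=2\lambda^{-1/18}.
\]
Finally $(\psi',\mathcal D\psi',E',B')=(\psi,D\psi,E,B)+o(1)$. Letting
$\lambda\to\infty$ we obtain \eqref{eq:mom} in the sense of distributions. Its
right hand side is bounded, so Proposition \ref{prop:mom} follows. \qed

\section{Appendix: proof of Proposition \ref{prop:gen}}\label{app:gen}

We use standard facts on $H$, see \cite{RS}: there are finitely many negative
eigenvalues and no positive ones, the corresponding eigenfunctions decay
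exponentially and satisfy unique continuation, and analytic perturbation theory
applies.

\emph{Openness.} On the space of continuous functions vanishing at infinity,
$(-\Delta+\kappa^2)^{-1}V$ is compact and depends continuously in norm on
$\kappa\ge0$ and $V$. The condition at $0$ in (H2) says that $1+(-\Delta)^{-1}V$ is
invertible. So it is an open condition, and near such a $V$ the eigenvalues stay
uniformly away from $0$. Their total multiplicity is then locally constant. Simple
eigenvalues, and their eigenfunctions in $H^1$, depend continuously on $V$. Hence
so does $K_{jk}:=\nabla\phi_j\times\nabla\phi_k\in L^1$. Thus (H2)--(H4) define an
open set.

\emph{Density.} We may start from $V\in C_c^\infty$. We make finitely many
arbitrarily small perturbations within $C_c^\infty$, each preserving the open
conditions already achieved. First we replace $V$ by $(1+t)V$, so that
$1+(-\Delta)^{-1}V$ is invertible. This is possible by compactness.

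Outside a large ball the eigenfunctions are real analytic and not identically zero.
So the product of two of them is not identically zero. If $\phi,\varphi$ are real
orthonormal eigenfunctions with the same eigenvalue, choose a real
$v\in C_c^\infty$ with $\int v\phi\varphi\ne0$. The perturbation $tv$ splits this
eigenvalue at first order. After finitely many steps (H2) holds.

Let $\kappa_j=\sqrt{-e_j}$. From $\phi_j=-(-\Delta+\kappa_j^2)^{-1}V\phi_j$ we get
\[
\phi_j(r\sigma)=r^{-1}e^{-\kappa_jr}(c_j(\sigma)+o(1))\qquad\text{as }r\to\infty,
\]
uniformly in $\sigma\in S^2$. Here $c_j\not\equiv0$, since otherwise every
spherical harmonic component of $\phi_j$ would vanish for large $r$. The $\kappa_j$
are distinct, so $\phi_1^2,\dots,\phi_n^2$ are linearly independent. The derivative
of $e_j$ in the direction $v$ is $\int v\phi_j^2$. Thus
$V\mapsto(e_1,\dots,e_n)$ is a submersion, and we can avoid the finitely many
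hyperplanes on which (H3) fails.

Next we arrange that $K_{jk}\not\equiv0$. We have $J_{jk}\not\equiv0$, because
$\dv J_{jk}=-\omega_{jk}\phi_j\phi_k$. Choose a unit vector $\xi$ and a real
$v_0\in C_c^\infty$ with $v_0\,\xi\times J_{jk}\not\equiv0$, and let
$v=v_0\cos(\lambda\xi\cdot x)$ with $\lambda$ large. Denote by a dot the derivative
in the direction $v$. Then $(H-e_l)\dot\phi_l=(\dot e_l-v)\phi_l$,
$(\phi_l,\dot\phi_l)=0$ and $\dot e_l=O(\lambda^{-2})$. Therefore
\[
(H-e_l)(\dot\phi_l+\lambda^{-2}v\phi_l)=\dot e_l\phi_l
-\lambda^{-2}\big((\Delta v+\lambda^2v)\phi_l+2\nabla v\cdot\nabla\phi_l\big).
\]
The terms of size $\lambda^{-1}$ on the right oscillate with frequency $\lambda$, so
the right hand side is $O(\lambda^{-2})$ in $H^{-1}$. Hence
$\dot\phi_l=-\lambda^{-2}v\phi_l+O(\lambda^{-2})$ in $H^1$, and
\[
\dot K_{jk}=\lambda^{-1}\sin(\lambda\xi\cdot x)\,v_0\,\xi\times J_{jk}
+O(\lambda^{-2})\quad\text{in }L^1 .
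\]
This is not zero for large $\lambda$. So if $K_{jk}\equiv0$ for $V$, then
$K_{jk}\not\equiv0$ for $V+tv$ with $t\ne0$ small. We do this for each pair $j<k$.

Finally we replace $V$ by $\tau^2V(\tau x)$. This preserves (H2) and (H3), and it
turns (H4) into the conditions
\[
\int_{S^2}|\widehat K_{jk}(\tau\omega_{jk}\sigma)|^2d\sigma\ne0,\qquad j<k .
\]
Since $K_{jk}$ is nonzero and decays exponentially, each integral is a real analytic
function of $\tau>0$ which does not vanish identically. So (H4) holds for all
$\tau\ne1$ close to $1$. \qed

\end{document}
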